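\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{question}{Question}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SF}{\mathbb{S}}
\newcommand{\ve}{\epsilon}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}

\title[The Hopf singularity in the Ginzburg-Landau model]{The splitting of the Hopf singularity in the Ginzburg-Landau model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cone over the Hopf fibration is an energy minimizing map from $\R^4$ to $\SF^2$ with an isolated, topologically nontrivial singularity. We prove that it has no Ginzburg-Landau counterpart: every minimal solution $u:\R^4\to\R^3$ of $\Delta u=(|u|^2-1)u$ with bounded zero set is constant. No symmetry or energy bound is assumed. It follows that minimizing point defects $u:\R^4\to\R^m$, $m\geq2$, exist only for $m=4$. We also determine what replaces the point defect. In the unit ball with Hopf boundary data and coherence length $\ve$, the zeros of the minimizers approach a round circle whose radius has the exact order $\ve^{1/3}$, and the minimal energy lies below that of the cone by the exact order $\ve^{4/3}$.
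\end{abstract}

\maketitle

\section{Point defects in the Ginzburg-Landau and harmonic map models}

The basic model for defects of a vector order parameter is the Ginzburg-Landau system
\begin{equation}\label{gl}
\Delta u=(|u|^2-1)u,\qquad u:\R^d\to\R^m .
\end{equation}
It is the Euler-Lagrange equation of $E:=E_1$, where
\[
E_\ve(u,\Omega):=\int_\Omega\Big(\frac12|\nabla u|^2+\frac1{4\ve^2}(1-|u|^2)^2\Big).
\]
A solution is \emph{minimal} in an open set $\Omega$ if $E(u,\supp\phi)\leq E(u+\phi,\supp\phi)$ for every $\phi\in C_0^\infty(\Omega;\R^m)$. Entire minimal solutions are what one sees when minimizers of $E_\ve$ are magnified by the factor $1/\ve$. We call \emph{point defect} a nonconstant entire minimal solution such that $|u(x)|\to1$ as $|x|\to\infty$.

For $d=m$ the model point defect is the radial vortex $f(|x|)x/|x|$. Up to isometries it is the only nonconstant minimal solution when $d=2$, by the work of Mironescu \cite{mir} and Sandier \cite{san}. Millot and Pisante \cite{mp} proved the same for $d=3$ under a natural energy bound. Its minimality in all higher dimensions is due to Pisante \cite{pis}, and its minimality in the unit ball was recently obtained by Ignat and Nguyen \cite{in}. For $d>m$, Farina \cite{far} proved that there are no point defects when $m=2$ and $d=3,4$ (cf. also \cite{ss}). In those cases a point cannot carry a topological charge. The first pair with $d>m$ and $\pi_{d-1}(\SF^{m-1})\neq0$ is $(d,m)=(4,3)$, and for this pair the problem has, to our knowledge, remained open.

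\begin{question}
Does \eqref{gl} have a point defect $u:\R^4\to\R^3$?
\end{question}

The theory of harmonic maps points to a positive answer. Identify $\R^4$ with the quaternions $\HH$ and $\R^3$ with $\im\HH$, and let
\[
h(x):=\frac{x\,i\,\bar x}{|x|^2}
\]
be the cone over the Hopf fibration. Coron and Gulliver \cite{cg} proved that $h$ minimizes the Dirichlet energy among maps into $\SF^2$, as $x/|x|$ does in dimension three \cite{bcl,lin}. Moreover, \eqref{gl} has a solution $f(|x|)h(x)$ with $f(0)=0$ and $f(\infty)=1$ (cf. \cite{fg}). Nevertheless, the answer is negative.

\begin{theorem}\label{th1}
Let $u:\R^4\to\R^3$ be a nonconstant minimal solution of \eqref{gl}. Then outside every ball there is a flat three dimensional disc on whose boundary $u$ does not vanish and has degree $\pm1$. In particular the zero set of $u$ is unbounded, and there is no point defect from $\R^4$ to $\R^3$.
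\end{theorem}

The Hopf singularity must therefore be resolved at a scale larger than $\ve$. Our second result gives this scale and the limiting profile.

\begin{theorem}\label{th2}
Let $u_\ve$ be any minimizer of $E_\ve(\cdot,B_1)$, $B_1\subset\R^4$, with $u_\ve=h$ on $\partial B_1$. Set $Z_\ve:=u_\ve^{-1}(0)$ and $\rho_\ve:=\frac12\diam Z_\ve$. There is a constant $C$ such that for $\ve\ll1$:
\begin{itemize}
\item[(i)] $4\pi^2-C\ve^{4/3}\leq E_\ve(u_\ve,B_1)\leq4\pi^2-C^{-1}\ve^{4/3}$.
\item[(ii)] $C^{-1}\ve^{1/3}\leq\rho_\ve\leq C\ve^{1/3}$.
\item[(iii)] Every sequence $\ve\to0$ has a subsequence for which there are points $x_\ve\to0$ and unit vectors $a,c\in\R^3$ such that
\[
u_\ve(x_\ve+\rho_\ve x)\to\frac{xa\bar x-c}{|xa\bar x-c|}
\]
in $H^1_{\mathrm{loc}}(\R^4)$ and in $C^1_{\mathrm{loc}}(\R^4\setminus\Gamma)$, where $\Gamma:=\{xa\bar x=c\}$ is a round unit circle. In addition, $(Z_\ve-x_\ve)/\rho_\ve\to\Gamma$ in the Hausdorff distance.
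\end{itemize}
\end{theorem}

Theorem \ref{th1} completes the list of targets admitting a point defect in dimension four. It also has a local form, valid for arbitrary boundary conditions, which says that the zeros of a minimizer of $E_\ve$ never form an isolated cluster of size $O(\ve)$.

\begin{corollary}\label{cor}
{\rm(i)} For $m\geq2$, a point defect $u:\R^4\to\R^m$ exists if and only if $m=4$.

{\rm(ii)} For every $K>0$ there is $K'>K$ such that every minimal solution $u:B_{K'}\subset\R^4\to\R^3$ with $|u|\leq1$ and $u(0)=0$ has a zero in $B_{K'}\setminus B_K$.
\end{corollary}

This splitting differs from that of a vortex of degree two, which is already unfavourable at leading order. The cone $h$ is the unique minimizer of the limit problem, and $u_\ve$ does converge to it. The ring is selected by a correction to the energy that vanishes with $\ve$. We do not determine whether $\ve^{-1/3}\rho_\ve$ converges, and we do not classify the minimal solutions with unbounded zero set.

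\section{The Hopf cone and the ring maps}

Let us first describe the mechanism formally. The map $h$ belongs to a family of harmonic maps which are singular along circles of radius $\lambda$, and which all give equality in one null Lagrangian inequality. Opening the point into such a circle therefore costs only the energy needed to restore the boundary values, which is of order $\lambda^4$. On the other hand, relaxing the constraint $|u|=1$ saves an energy of order $\ve$ per unit length of singular curve. The sum $\lambda^4-\ve\lambda$ is smallest for $\lambda\sim\ve^{1/3}$. Lemmas \ref{lower} and \ref{upper} below turn this into inequalities.

\subsection*{Notation and known facts}
Entire solutions of \eqref{gl} satisfy $|u|\leq1$, as do the minimizers of Theorem \ref{th2}. We include this bound in the definition of a minimal solution. It gives $|\nabla u|\leq C$ at distance at least $1$ from the boundary. We write
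\[
w:=1-|u|^2,\qquad \Theta(x,r):=r^{-2}E(u,B_r(x)),
\]
and $\Theta_n$ for the same quantity computed for a map $n$ into $\SF^2$. A \emph{minimizing map} is a local minimizer of the Dirichlet energy among such maps. A \emph{minimizing cone} is a $0$-homogeneous minimizing map. Its \emph{density} is the constant $\Theta_n(0,r)$. A \emph{straight hedgehog} is a map equal to $(x',x_4)\mapsto x'/|x'|$ up to isometries, and it has density $2\pi^2$. The elements of
\[
\mathcal H:=\{Q\circ h\circ A:\ Q\in O(3),\ A\in O(4)\}
\]
satisfy $|\nabla n|^2=8/|x|^2$ and have density $4\pi^2$. We use the following standard results.

\smallskip
(F1) \emph{Monotonicity.} For minimal solutions and for minimizing maps,
\[
\Theta(x,r)-\Theta(x,s)\geq\int_{B_r(x)\setminus B_s(x)}\frac{|(z-x)\cdot\nabla u(z)|^2}{|z-x|^4}\,dz,\qquad s<r.
\]

(F2) \emph{Small energy} \cite{cs}. There are $\eta_0>0$ and $r_0\geq1$ such that, if $r\geq r_0$ and $\Theta(x,r)\leq\eta_0$, then
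\begin{equation}\label{small}
|u|\geq\tfrac12,\qquad|\nabla u|\leq Cr^{-1},\qquad w+|\nabla w|\leq Cr^{-2}\qquad\text{in }B_{r/4}(x).
\end{equation}
The quoted result bounds the energy density by $Cr^{-2}$. The estimates for $w$ then follow from $-\Delta w+2|u|^2w=2|\nabla u|^2$ by comparison and the interior gradient estimate. There is also a boundary version \cite{chl,clr}. Suppose that minimizers of $E_\ve$ with a fixed smooth $\SF^2$-valued boundary datum converge in $H^1(B_1)$. Then their energy densities are uniformly bounded on compact subsets of $\overline{B_1}$ that avoid the singular set of the limit.

(F3) \emph{Minimizing maps} \cite{su1,su2,bcl}. In dimension four, a minimizing map is analytic outside a closed set of dimension at most one, so its regular set in a connected domain is connected. It is smooth near a smooth boundary carrying smooth data. The nonconstant minimizing cones $\R^3\to\SF^2$ are the maps $Qx/|x|$, $Q\in O(3)$. Consequently, at a singular point $p\neq0$ of a minimizing cone $\R^4\to\SF^2$, every tangent map is a straight hedgehog.

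(F4) \emph{Compactness} (cf. \cite{lw1} and the appendix of \cite{cl}). Let $u_k$ be minimal in $B_{Lr_k}(x_k)$, with $r_k\to\infty$ and $\Theta(x_k,Lr_k)$ bounded. Then a subsequence of $u_k(x_k+r_k\,\cdot)$ converges strongly in $H^1_{\mathrm{loc}}(B_L)$ to a minimizing map $n$, and the rescaled potential terms tend to $0$ in $L^1_{\mathrm{loc}}$. By (F2), the convergence is $C^1_{\mathrm{loc}}$ on the regular set of $n$.

\subsection*{A null Lagrangian}
Let $e_0,\dots,e_3$ be the basis $1,i,j,ij$ of $\HH$. For $y\in\SF^2$, left multiplication by $y$ is a complex structure on $\R^4$. It is also one on $T_y\SF^2$, where it equals $y\times\cdot$. For an $\SF^2$-valued map $n$ and an $\R^3$-valued map $v$ we set
\[
q(n):=\frac14\sum_{\alpha=0}^3|dn(ne_\alpha)-n\,dn(e_\alpha)|^2,\qquad
N(v):=\frac12\sum_{l=1}^3\sum_{\alpha=0}^3e_l\cdot\big(dv(e_\alpha)\times dv(e_le_\alpha)\big).
\]
Thus $q(n)$ is the squared norm of the antilinear part of $dn$. The equation $q(n)=0$ is the classical integrability condition for the orthogonal almost complex structure defined by $n$ (cf. \cite{wood,sv}). Since $N$ is a linear combination of $2\times2$ minors, the integral
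\[
\mathcal N_R(v):=\int_{B_R}N(v)
\]
depends only on the trace of $v\in H^1(B_R)$. We use the same notation when only the trace is given. The next identity plays the role of Lin's inequality \cite{lin} for $x/|x|$.

\begin{lemma}\label{null}
Every $H^1$ map $n$ into $\SF^2$ satisfies $\frac12|\nabla n|^2=N(n)+q(n)$. If
\begin{equation}\label{U}
U(x)=xa\bar x+\im(xb)-c,\qquad a,c\in\im\HH,\quad b\in\HH,
\end{equation}
then $q(U/|U|)=0$ wherever $U\neq0$. Moreover, $h$ is the only minimizer of the Dirichlet energy in $H^1(B_1;\SF^2)$ with its boundary values, and $\mathcal N_R(h)=4\pi^2R^2$.
\end{lemma}

\begin{proof}
Expanding the squares gives
\[
q(n)=\frac12|\nabla n|^2-\frac12\sum_{l,\alpha}n_l\;n\cdot\big(dn(e_\alpha)\times dn(e_le_\alpha)\big).
\]
The cross products are parallel to $n$, so the subtracted term is $N(n)$.

Next, $dU(v)=\im\big(v(2a\bar x+b)\big)$. Left multiplication by $y\in\SF^2$ preserves the splitting $\HH=\mathrm{span}(1,y)\oplus T_y\SF^2$. Hence the projection of $dU$ to $T_y\SF^2$ is complex linear for every $y$. Taking $y=U/|U|$ we get $q(U/|U|)=0$. We also note that $dU$ is $|2a\bar x+b|$ times a Riemannian submersion, so that
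\begin{equation}\label{gradU}
\Big|\nabla\frac U{|U|}\Big|^2=\frac{2|2a\bar x+b|^2}{|U|^2}.
\end{equation}

In particular $q(h)=0$. Thus $\mathcal N_R(h)=4\pi^2R^2$, the map $h$ is a minimizer, and any other minimizer $n$ has $q(n)=0$. By (F3), $n$ is smooth near $\partial B_1$. At $x\in\partial B_1$ the vector $nx=xi$ is tangent to the Hopf fibre, so $n\,dn(x)=dn(xi)=0$. The extension of $n$ by $h$ outside $B_1$ is therefore $C^1$ and harmonic across $\partial B_1$. By analyticity, $n=h$.
\end{proof}

\begin{lemma}\label{lower}
Let $u\in C^1(\overline{B_R};\R^3)$ satisfy $|u|\leq1$, and $|u|\geq\frac12$ on $\partial B_R$. Then, with $n=u/|u|$,
\[
E(u,B_R)\geq\mathcal N_R(n)+\int_{\{|u|\geq1/2\}}q(n)-C\int_{B_R}w|\nabla u|^2 .
\]
\end{lemma}

\begin{proof}
Let $\hat u:=u/\max(|u|,\frac12)$. Where $|u|\geq\frac12$ we have
\[
\tfrac12|\nabla u|^2\geq\tfrac12(1-w)|\nabla n|^2\geq N(\hat u)+q(n)-2w|\nabla u|^2 .
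\]
Elsewhere $w\geq\frac34$, so $|N(\hat u)|\leq Cw|\nabla u|^2$. It remains to integrate.
\end{proof}

\begin{lemma}\label{upper}
There is $\gamma>0$ with the following property. Let $C_0>0$, and let $R$ be large depending on $C_0$. Suppose that $u=|u|n$ is $C^1$ on $\{R/2\leq|x|\leq R\}$ and satisfies there
\[
|n-h|+R|\nabla(n-h)|\leq C_0R^{-3/4},\qquad 0\leq1-|u|\leq C_0R^{-2},\qquad\big|\nabla|u|\big|\leq C_0R^{-2}.
\]
Then there is a bounded $v\in H^1(B_R;\R^3)$ with $v=u$ on $\partial B_R$ and $E(v,B_R)\leq\mathcal N_R(n)-\gamma R^{2/3}$.
\end{lemma}

\begin{proof}
Let $\lambda:=\kappa R^{2/3}$, with $\kappa\in(0,1)$ to be fixed. Let $n_\lambda:=U/|U|$ with $U=xi\bar x-\lambda^2i$. This $H^1_{\mathrm{loc}}$ map is singular on the circle $\Gamma_\lambda=\{\lambda e^{i\theta}\}$. On the annulus it satisfies
\[
|n_\lambda-h|+R|\nabla(n_\lambda-h)|\leq C\lambda^2R^{-2}.
\]
Take a cutoff $\chi\in C_0^\infty(B_R;[0,1])$, equal to $1$ on $B_{R/2}$, with $|\nabla\chi|\leq C/R$. Let $\tilde n$ be the normalization of $\chi n_\lambda+(1-\chi)n$. Then $q(\tilde n)=0$ in $B_{R/2}$. On the annulus, since $q(h)=0$,
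\[
q(\tilde n)^{1/2}\leq C\big(|\nabla(\tilde n-h)|+R^{-1}|\tilde n-h|\big).
\]
By Lemma \ref{null},
\[
\frac12\int_{B_R}|\nabla\tilde n|^2\leq\mathcal N_R(n)+CC_0^2R^{1/2}+C\lambda^4R^{-2}.
\]
Now let $\zeta:=(1-\dist(\cdot,\Gamma_\lambda))^+$ and $v:=\psi\tilde n$, where $\psi:=1-t\zeta-(1-\chi)(1-|u|)$ and $t\in(0,1)$. We have
\[
E(v,B_R)-\frac12\int_{B_R}|\nabla\tilde n|^2=\int_{B_R}\Big(\frac12|\nabla\psi|^2+\frac14(1-\psi^2)^2-\frac12(1-\psi^2)|\nabla\tilde n|^2\Big).
\]
The annulus contributes at most $CC_0^2$. The tube $\{\zeta>0\}$ has volume comparable to $\lambda$, and $|\nabla n_\lambda|^2\geq C^{-1}$ there by \eqref{gradU}. It contributes at most $(Ct^2-C^{-1}t)\lambda$. For a suitable universal $t$ this equals $-\gamma_1\lambda$ with $\gamma_1>0$. Altogether
\[
E(v,B_R)\leq\mathcal N_R(n)+CC_0^2R^{1/2}+(C\kappa^4-\gamma_1\kappa)R^{2/3},
\]
and it suffices to fix $\kappa$ small.
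\end{proof}

We need two classification results for maps into $\SF^2$. The first is not new. Cones with an isolated singularity are treated, for targets $\C P^n$, by Gianocca, Guerra and Ziener \cite[Theorem 1.2]{ggz}, who use the same reduction to three dimensions (cf. also \cite{riv}). We include a short proof.

\begin{lemma}\label{cones}
A nonconstant minimizing cone $n:\R^4\to\SF^2$ which is smooth outside the origin belongs to $\mathcal H$. Every nonconstant minimizing cone has density at least $2\pi^2$.
\end{lemma}

\begin{proof}
Let $s_1,s_2$ be the singular values of $dn:\R^4\to T_n\SF^2$. Set $g_{\alpha\beta}:=\partial_\alpha n\cdot\partial_\beta n$ and $\xi_\alpha:=n\times\partial_\alpha n$. From $\Delta n=-|\nabla n|^2n$ we get
\[
\Delta\xi_\alpha=-2|\nabla n|^2\xi_\alpha+2\sum_\beta\partial_\beta n\times\partial_{\alpha\beta}n .
\]
Since $n\cdot\partial_{\alpha\beta}n=-g_{\alpha\beta}$, this gives
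\[
\sum_\alpha\xi_\alpha\cdot(-\Delta\xi_\alpha-|\nabla n|^2\xi_\alpha)=|\nabla n|^4-2|g|^2=-(s_1^2-s_2^2)^2 .
\]
The second variation $\int|\nabla\xi|^2-|\nabla n|^2|\xi|^2$ is nonnegative on the fields $\zeta\xi_\alpha$ with $\zeta\in C_0^\infty(\R^4\setminus\{0\})$. Summing over $\alpha$,
\[
\int(s_1^2-s_2^2)^2\zeta^2\leq\int|\nabla n|^2|\nabla\zeta|^2 .
\]
Taking $\zeta=\zeta_0(L^{-1}\log|x|)$ and letting $L\to\infty$, we find $s_1=s_2$. Thus $n|_{\SF^3}$ is harmonic and horizontally weakly conformal, that is, a harmonic morphism. By Baird and Wood \cite{bw}, it equals $\psi\circ h$ up to an isometry of $\SF^3$, with $\psi:\SF^2\to\SF^2$ weakly conformal.

For $V\in H^1(B^3;\SF^2)$, the Dirichlet integral of $V(xi\bar x)$ on $B^4$ is $\pi$ times that of $V$ on $B^3$. Hence $\psi(y/|y|)$ is minimizing, and $\psi\in O(3)$ by (F3).

Finally, if a minimizing cone has a singular point $p\neq0$, then by (F1) and (F3) its density is at least $\Theta_n(p,0^+)=2\pi^2$.
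\end{proof}

The second result is a form of Kerr's theorem that allows singularities. We follow the usual twistor construction, in which the maps \eqref{U} correspond to real quadrics (cf. \cite{sv}).

\begin{lemma}\label{kerr}
If $n:\R^4\to\SF^2$ is a minimizing map with $q(n)=0$, then $n=U/|U|$ for some $U\not\equiv0$ of the form \eqref{U}.
\end{lemma}

\begin{proof}
View $\HH^2$ as $\C^4$ by left multiplication. The formulas $x=z^{-1}z'$, $y=z^{-1}iz$ identify the complement of the line $\{z=0\}$ in $\C P^3=\{[z,z']\}$ with $\R^4\times\SF^2$. We have $\delta x=z^{-1}(\delta z'-\delta z\,x)$ and $\delta y=[y,z^{-1}\delta z]$. So the complex structure at $(x,y)$ is $(\delta x,\delta y)\mapsto(y\,\delta x,y\,\delta y)$. Since $q(n)=0$, the graphs of $n$ and $-n$ over the regular set are complex surfaces. Their complex orientations are induced by one and the same orientation of $\R^4$. They have locally finite volume in $\R^4\times\SF^2$, because $\nabla n\in L^2_{\mathrm{loc}}$ has rank at most two. The sum $T$ of the two graphs is thus a positive, locally rectifiable current.

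We claim that $T$ is closed. Let $\phi$ be a test $3$-form and $\iota(x,y):=(x,-y)$. Then
\[
T(d\phi)=\int_{\R^4}(\mathrm{id},n)^*d(\phi+\iota^*\phi).
\]
Since $\iota$ reverses the orientation of $\SF^2$, the part of $\phi+\iota^*\phi$ of degree two in $dy$ has zero integral on each sphere $\{x\}\times\SF^2$. It is therefore exact in $y$. After subtracting the differential of a test form, we may replace $\phi+\iota^*\phi$ by a form $\phi'$ of degree at most one in $dy$. Extend $\phi'$ to a test form of the same type on $\R^4\times\R^3$. Then $(\mathrm{id},n)^*d\phi'$ is at most quadratic in $\nabla n$. Approximating $n$ in $H^1_{\mathrm{loc}}$ by smooth $\R^3$-valued maps shows that its integral is zero.

By King's theorem \cite{king}, a closed positive locally rectifiable current is a holomorphic chain. So $\supp T$ is an analytic surface. It extends across the line $\{z=0\}$ by the Remmert-Stein theorem. By Chow's theorem, it is the zero set of a reduced homogeneous polynomial $F$. For a regular point $x$, the line $\{x\}\times\SF^2$ meets this surface transversally, in exactly the two points $y=\pm n(x)$. Hence $F$ is quadratic. The surface is invariant under $\iota$, which is induced by left multiplication by $j$. After multiplying $F$ by a constant, we may assume that $F(jz,jz')=\overline{F(z,z')}$. Such quadratic forms constitute a real vector space of dimension $10$.

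For $U$ as in \eqref{U}, define $F_U$ by
\[
zU(z^{-1}z')\bar z=z'a\bar z'+\im(z'b\bar z)-zc\bar z\ \in\ \R i+F_U(z,z')j,\qquad F_U\in\C .
\]
This quadratic polynomial satisfies $F_U(\tau z,\tau z')=\tau^2F_U(z,z')$ for $\tau\in\C$, so it is holomorphic. It also satisfies $F_U(jz,jz')=\overline{F_U(z,z')}$, and it vanishes exactly when $U(x)\in\R y$. The linear map $U\mapsto F_U$ is therefore injective. Since \eqref{U} has $10$ real parameters, $F=F_U$ for some $U$. At regular points we obtain $U\neq0$ and $n=\pm U/|U|$. The sign is constant because the regular set is connected.
\end{proof}

\section{Proof of Theorem \ref{th1}}

We first bound the energy of an entire minimal solution, so that it can be blown down. If the theorem fails, all blow-downs lie in $\mathcal H$. We then show that $u$ approaches one Hopf cone fast enough for Lemma \ref{upper} to apply, and compare the result with Lemma \ref{lower}. The energy bound uses the averaged projection of Hardt, Kinderlehrer and Lin \cite{hkl}.

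\begin{lemma}\label{growth}
Every minimal solution $u:\R^4\to\R^m$, $m\geq3$, satisfies $E(u,B_R)\leq CR^2$ for $R\geq2$.
\end{lemma}

\begin{proof}
Let $e(r):=E(u,B_r)$, $r\geq2$, and let $g$ be the harmonic extension of $u|_{\partial B_r}$. Expansion in spherical harmonics gives
\[
\int_{B_r}|\nabla g|^2\leq\|u\|_{L^2(\partial B_r)}\|\nabla u\|_{L^2(\partial B_r)}\leq Cr^{3/2}e'(r)^{1/2}.
\]
For $|p|<\frac12$ and $|y|\leq1$, let $\pi_p(y)$ be the point where the half-line from $p$ through $y$ meets $\SF^{m-1}$. Then $|\nabla\pi_p(y)|\leq C/|y-p|$ and $|\pi_p(y)-y|\leq C(1-|y|)$. Since $|y-p|^{-2}$ is integrable in $p$, we can choose $p$ such that $\pi_p\circ g\in H^1(B_r)$ and $\pi_p\circ u\in H^1(\partial B_r)$, with Dirichlet integrals at most $C$ times those of $g$ and $u|_{\partial B_r}$.

As a competitor, take $\pi_p\circ g(\frac r{r-1}x)$ in $B_{r-1}$, and interpolate linearly along radii to $u|_{\partial B_r}$ in the remaining shell. This gives $e\leq Cr^{3/2}(e')^{1/2}+Ce'$. Since $e'\leq Cr^3$, we obtain $e^2\leq Cr^3e'$. If $e(R)>0$, integrating $e'/e^2$ from $R$ to $\infty$ yields $1/e(R)\geq C^{-1}R^{-2}$.
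\end{proof}

Let $\mathcal M$ be the set of maps $M\circ h\circ A:\SF^3\to\SF^2$, where $M$ is a conformal diffeomorphism of $\SF^2$ and $A\in O(4)$. These maps are harmonic, because $h$ is a harmonic morphism. The following spectrum goes back to Urakawa \cite{ura}.

\begin{lemma}\label{jacobi}
The Jacobi operator $J$ of $h:\SF^3\to\SF^2$ has its spectrum in $\{-1,0\}\cup[3,\infty)$. Every element of its kernel has the form $\frac d{d\tau}\big|_{\tau=0}M_\tau\circ h\circ A_\tau$, for one-parameter groups of conformal maps $M_\tau$ and rotations $A_\tau$.
\end{lemma}

\begin{proof}
Write a tangent field along $h$ as $\xi=x(fj)\bar x$ with $f:\SF^3\to\C$. Let $X_l$ be the derivative along $xe_l$, $l=1,2,3$. Then $X_l\xi=x\big((X_lf)j+[e_l,fj]\big)\bar x$, and so
\[
\int_{\SF^3}|\nabla\xi|^2-8|\xi|^2=\int_{\SF^3}|X_1f+2if|^2+|X_2f|^2+|X_3f|^2-4|f|^2 .
\]
On spherical harmonics of degree $k$, the operator $X_1$ has the eigenvalues $i\nu$, $\nu=-k,-k+2,\dots,k$, each of complex multiplicity $k+1$. The eigenvalues of $J$ are therefore $k(k+2)+4\nu$, which proves the first claim. The kernel corresponds to $(k,\nu)=(0,0)$ and $(2,-2)$, and has real dimension $2+6$. The rotations $x\mapsto xe^{\tau e_l}$, $l=2,3$, give the constant functions $f$. The conformal fields of $\SF^2$ give six independent fields that are constant along the fibres, that is, with $\nu=-2$.
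\end{proof}

The next lemma adapts the integrability argument of Allard and Almgren \cite{aa}.

\begin{lemma}\label{rate}
Let $u:\R^4\to\R^3$ be a minimal solution such that all limits of $u(r\,\cdot)$ as $r\to\infty$ belong to $\mathcal H$. Then, after orthogonal changes of variables in the domain and the range, $n=u/|u|$ satisfies for $|x|$ large
\begin{equation}\label{decay}
|n-h|+|x||\nabla(n-h)|\leq C|x|^{-3/4},\qquad|\nabla u|^2+w+|\nabla w|\leq C|x|^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\theta\in(0,\frac14)$ such that
\begin{equation}\label{theta}
\Theta_h(x,\theta|x|)<\eta_0\qquad\text{for all }x\neq0 .
\end{equation}
By (F4), $\Theta(x,\theta|x|)\leq\eta_0$ for large $|x|$, and (F2) gives the second estimate. We have $\Delta n+|\nabla n|^2n=-2\nabla\log|u|\cdot\nabla n$. On a cylinder $[t_0-1,\infty)\times\SF^3$, with $t=\log|x|$, this reads
\begin{equation}\label{cyl}
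n_{tt}+2n_t+\Delta_{\SF^3}n+(|n_t|^2+|\nabla_{\SF^3}n|^2)n=O(e^{-t}).
\end{equation}
Let $\alpha:=\frac34$ and
\[
\delta(t):=\inf_{\varphi\in\mathcal M}\|n-\varphi\|_{C^1([t-1,t+1]\times\SF^3)},\qquad t\geq t_0 .
\]
This function is bounded and tends to $0$. We claim that $\delta(t)\leq Ce^{-\alpha t}$.

Otherwise $e^{\alpha\tau_k}\delta(\tau_k)\to\infty$ for some $\tau_k$. Choose $t_k$ at which $\delta(t)e^{-\alpha|t-\tau_k|}$ is at least half of its supremum, and set $\delta_k:=\delta(t_k)$. Then
\[
e^{\alpha t_k}\delta_k\to\infty,\qquad t_k\to\infty,\qquad\delta(t_k+s)\leq2e^{\alpha|s|}\delta_k .
\]
Take $\varphi_k\in\mathcal M$ within $2\delta_k$ of $n$ on $[t_k-1,t_k+1]\times\SF^3$. Up to a subsequence, $\varphi_k$ converges in $C^1$, hence smoothly, to an element of $\mathcal H$. We may assume that this element is $h$.

The oscillation of $n(s,\cdot)$ in $C^1(\SF^3)$ over $|s-t|\leq1$ is at most $2\delta(t)$. Summing over consecutive intervals, we see that $\xi_k(s,\cdot):=(n(t_k+s,\cdot)-\varphi_k)/\delta_k$ satisfies $|\xi_k|+|\nabla\xi_k|\leq Ce^{\alpha|s|}$. Subtract the equation of $\varphi_k$ from \eqref{cyl}, and note that $e^{-t_k}/\delta_k\to0$. By $W^{2,p}$ estimates, a subsequence of $\xi_k$ converges in $C^1_{\mathrm{loc}}(\R\times\SF^3)$ to a tangent field $\xi$ along $h$ with
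\[
\xi_{ss}+2\xi_s=J\xi,\qquad|\xi|\leq Ce^{\alpha|s|}.
\]
An eigenvalue $\mu$ of $J$ produces the exponents $-1\pm\sqrt{1+\mu}$. By Lemma \ref{jacobi}, the only exponent in $(-1,1)$ is the simple root $0$, for $\mu=0$. Hence $\xi$ is independent of $s$ and lies in $\ker J$. Let $M_\tau$ and $A_\tau$ be the groups given by that lemma. The maps $M_{\delta_k}\circ\varphi_k\circ A_{\delta_k}\in\mathcal M$ equal $\varphi_k+\delta_k\xi+o(\delta_k)$ in $C^1$. This gives $\delta(t_k)=o(\delta_k)$, a contradiction.

Summing the oscillations once more, we find that $n(t,\cdot)$ converges in $C^1$ at the rate $e^{-\alpha t}$, and that $|n_t|\leq Ce^{-\alpha t}$. The limit lies in $\mathcal H$ by assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Suppose that there is no such disc outside some ball. By Lemma \ref{growth} and (F1), $\Theta(0,r)$ has a finite positive limit as $r\to\infty$. By (F1) and (F4), every sequence $r_k\to\infty$ has a subsequence along which $u(r_k\,\cdot)$ converges to a nonconstant minimizing cone $n_\infty$.

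Assume that $n_\infty$ has a singular point $p\neq0$. Its tangent maps at $p$ are straight hedgehogs. So there is an arbitrarily small three dimensional disc centred at $p$ whose boundary lies in the regular set, and on whose boundary $n_\infty$ has degree $\pm1$. By uniform convergence, $u(r_k\,\cdot)$ has the same degree there for large $k$, against our assumption. Hence $n_\infty\in\mathcal H$ by Lemma \ref{cones}, and Lemma \ref{rate} applies.

By \eqref{decay}, $\int_{B_R}w|\nabla u|^2\leq C\log R$, and the hypotheses of Lemma \ref{upper} hold for all large $R$ with a fixed $C_0$. Lemmas \ref{lower} and \ref{upper} and the minimality of $u$ give
\[
\mathcal N_R(n)-C\log R\leq E(u,B_R)\leq\mathcal N_R(n)-\gamma R^{2/3}.
\]
This is impossible for large $R$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) The cases $m=2$, $3$ and $4$ are \cite{far}, Theorem \ref{th1} and \cite{pis}, respectively. Let $m\geq5$. Lemma \ref{growth}, (F1) and (F4) hold for these targets too, so a minimal solution blows down to a minimizing cone $\R^4\to\SF^{m-1}$. Minimizing maps from four dimensional domains to $\SF^l$, $l\geq4$, are smooth \cite[Theorem 1]{lw2}. The cone is therefore constant, and (F1) gives $\Theta(0,r)=0$ for all $r$.

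(ii) Otherwise there are counterexamples with $K$ fixed and $K'\to\infty$. A subsequence converges in $C^1_{\mathrm{loc}}$ to an entire minimal solution that vanishes at $0$. By Lemma \ref{growth} it is not identically zero, so it is nonconstant. Theorem \ref{th1} gives a disc outside $B_K$ with boundary degree $\pm1$. For large $K'$ the counterexamples have a zero in this disc, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{th2}}

We proceed in three steps. First we locate the scale $r$ of the defect and identify the limit at this scale by Lemma \ref{kerr}, which proves (iii). Next we show that the error term in Lemma \ref{lower} is at most of order $r$, which bounds $r$ from below. Finally, an almost conserved flux compares the ring with the boundary datum and bounds $r$ from above.

The second step rests on the following lemma. Its proof is the method of Naber and Valtorta \cite{nv}, in the simple case where the density is pinched.

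\begin{lemma}\label{linear}
There are $\delta>0$ and $C$ such that, if $u$ is minimal in $B_{9L}$, $L\geq r_0$, and $\Theta(x,8L)\leq2\pi^2+\delta$ for all $x\in B_L$, then $\int_{B_L}w|\nabla u|^2\leq CL$.
\end{lemma}

\begin{proof}
We begin with two consequences of compactness, for minimal solutions in the balls involved.

(a) \emph{For every $\delta>0$ and all large $K$, if $s\geq1$ and $\Theta(x,s)\geq\eta_0$, then $\Theta(x,Ks)\geq2\pi^2-\delta$.}

Otherwise take counterexamples with $K\to\infty$. By monotonicity, $[s,Ks]$ contains intervals whose ratio of endpoints tends to infinity and on which the increment of $\Theta(x,\cdot)$ tends to zero. Rescaling at their geometric midpoints, we obtain a minimizing cone with density in $[\eta_0,2\pi^2-\delta]$. This contradicts Lemma \ref{cones}.

(b) \emph{There is $\delta_0>0$ with the following property. Let $t\geq1/\delta_0$, $|\Theta(x,\cdot)-2\pi^2|\leq\delta_0$ on $[t,4t]$, and $A:=B_{3t}(x)\setminus B_{2t}(x)$. Then the quadratic form $v\mapsto t^{-2}\int_A|\partial_vu|^2$ has at most one eigenvalue below $\delta_0$.}

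Otherwise a limit is a nonconstant minimizing map in $B_4$ which, in $B_3\setminus B_2$, is $0$-homogeneous and has zero derivative along a two dimensional subspace. Near a point of this subspace in the annulus, it depends only on the polar angle in the orthogonal plane. Since its energy is finite, it is constant there. By analyticity it is constant everywhere, a contradiction.

Let $\delta\leq\delta_0$, and take $K\geq1/\delta_0$ as in (a). For $r_0\leq s\leq L$ set $Y_s:=\{x\in B_L:\Theta(x,s)>\eta_0\}$. We claim that, if $\delta$ is small enough,
\begin{equation}\label{mink}
|Y_s|\leq CLs^3 .
\end{equation}
We may assume that $\sigma:=Ks\leq L$. Let $S$ be a maximal $2\sigma$-separated subset of $Y_s$, and define
\[
\mu:=\sigma\sum_{x\in S}\delta_x,\qquad\Lambda:=\sup_{x\in\R^4,\ t\geq\sigma}\frac{\mu(B_t(x))}t,\qquad
\beta^2(x,t):=t^{-3}\inf_\ell\int_{B_t(x)}\dist(z,\ell)^2d\mu(z),
\]
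where $\ell$ ranges over lines. The number $\Lambda$ is finite, and radii $t\leq L$ suffice to compute it. For $z\in S$ set $\omega(z,t):=\Theta(z,4t)-\Theta(z,t)$. By (a), $|\Theta(z,\cdot)-2\pi^2|\leq\delta$ on $[\sigma,8L]$. Hence $\int_\sigma^{2L}\omega(z,t)\frac{dt}t\leq C\delta$.

Let $x\in S$. For $t<\sigma$ we have $\beta(x,t)=0$. For $\sigma\leq t\leq2L$, let $A$ be as in (b). For $z\in S\cap B_t(x)$, (F1) gives
\[
\int_A|(p-z)\cdot\nabla u(p)|^2dp\leq Ct^4\omega(z,t).
\]
Let $z_0$ minimize $\omega(\cdot,t)$ on $S\cap B_t(x)$. Subtracting, we get $\int_A|\partial_{z-z_0}u|^2\leq Ct^4\omega(z,t)$. Let $\ell$ be the line through $z_0$ along a lowest eigenvector of the form in (b). Then $\dist(z,\ell)^2\leq Ct^2\omega(z,t)$, and so
\[
\beta^2(x,t)\leq\frac Ct\int_{B_t(x)}\omega(z,t)\,d\mu(z).
\]
By Fubini's theorem, every ball $B$ of radius $r\leq2L$ satisfies
\begin{equation}\label{carl}
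\int_B\int_0^r\beta^2(x,t)\frac{dt}t\,d\mu(x)\leq C\delta\Lambda^2r,
\end{equation}
with $C$ independent of $\delta$ and $K$.

We now use the discrete Reifenberg theorem of \cite{nv} in the form of \cite[Theorem 1.1]{mis}. For a measure $\mu$ as above and $t\geq\sigma$, it states: if the left side of \eqref{carl} is at most $J_0r$ for all balls of radius $r\leq2t$, then every ball of radius $t$ has measure at most $C(1+J_0^{1/2})t$. We obtain $\Lambda\leq C(1+\delta^{1/2}\Lambda)$. Fixing $\delta$ small gives $\Lambda\leq C$. Thus $Y_s$ is covered by $CL/\sigma$ balls of radius $2\sigma$, which proves \eqref{mink}.

By (F2), $w|\nabla u|^2\leq Cs^{-4}$ in $B_L\setminus Y_s$, and $w|\nabla u|^2\leq C$ in all of $B_L$. Summing \eqref{mink} over $s=2^lr_0\leq L$ gives
\[
\int_{B_L}w|\nabla u|^2\leq C+CL\sum_{l\geq0}2^{-l}\leq CL.\qedhere
\]
\end{proof}

We now fix a sequence $\ve\to0$ and corresponding minimizers, and pass to subsequences freely. Constants may depend on the sequence. This suffices for (i) and (ii): if they failed with every uniform constant, there would be a sequence with no subsequence satisfying them.

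Set $R:=1/\ve$ and $u(x):=u_\ve(\ve x)$, so that $E(u,B_R)=R^2E_\ve(u_\ve,B_1)$. With $n=u/|u|$, let
\[
D:=\int_{\{|u|\geq1/2\}}q(n),\qquad I:=\int_{B_R}w|\nabla u|^2 .
\]
Lemma \ref{lower}, and Lemma \ref{upper} applied to $h$, give
\begin{equation}\label{both}
4\pi^2R^2+D-CI\leq E(u,B_R)\leq4\pi^2R^2-\gamma R^{2/3}.
\end{equation}
In particular,
\begin{equation}\label{DI}
D+\gamma R^{2/3}\leq CI .
\end{equation}

\begin{proof}[Proof of (iii)]
Since $E_\ve(u_\ve,B_1)\leq4\pi^2$, Lemma \ref{null} shows that $u_\ve\to h$ strongly in $H^1(B_1)$, and that the potential term tends to zero. We apply the boundary version of (F2), and then the equation for $w$, which vanishes on $\partial B_R$. This gives
\begin{equation}\label{bdry}
|u|\geq\tfrac12,\qquad|\nabla u|^2+w\leq CR^{-2}\qquad\text{in }B_R\setminus B_{R/2}.
\end{equation}
For each fixed $s\in(0,1)$ we have $\Theta(0,sR)\to4\pi^2$. By continuity there are $\varrho=o(R)$ and $p\in\overline{B_{R/2}}$ such that
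\begin{equation}\label{rho}
\Theta(p,\varrho)=\max_{|x|\leq R/2}\Theta(x,\varrho)=3\pi^2 .
\end{equation}
Since $h$ is smooth outside the origin, $p=o(R)$. With $\theta$ as in \eqref{theta}, define
\[
r:=\max\Big(\{\varrho\}\cup\big\{|x-p|:\ |x|\leq R/2,\ x\neq p,\ \Theta(x,\theta|x-p|)\geq\eta_0\big\}\Big).
\]
The convergence to $h$ gives $r=o(R)$. By (F2) and \eqref{bdry}, $w|\nabla u|^2\leq C(1+|x-p|)^{-4}$ for $|x-p|>r$. Hence
\begin{equation}\label{I}
I\leq C\log R+\int_{B_r(p)}w|\nabla u|^2 .
\end{equation}
By (F1) the last integral is at most $Cr^2$. So \eqref{DI} forces $r\geq C^{-1}R^{1/3}$. In particular $r\to\infty$, and $|u|\geq\frac12$ outside $\overline{B_r(p)}$.

By (F4), $u(p+r\,\cdot)$ converges to a minimizing map $n_\infty:\R^4\to\SF^2$, with $\Theta_{n_\infty}(0,1)\geq3\pi^2$. The convergence is strong, while the rescaled $w$ is bounded and tends to zero in measure. Thus \eqref{I} improves to $I=o(r^2)$. By \eqref{DI} we get $D=o(r^2)$, and therefore $q(n_\infty)=0$. Lemma \ref{kerr} gives $n_\infty=U/|U|$.

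If $a=0$ in \eqref{U}, then $n_\infty$ is a constant or a straight hedgehog. In both cases $\Theta_{n_\infty}\leq2\pi^2$, which is excluded. We may thus normalize $|a|=1$ and complete the square:
\[
U(x)=(x-x_0)\,a\,\overline{(x-x_0)}-c .
\]
Suppose that $c=0$, so that $n_\infty$ is a Hopf cone with vertex $x_0$. Then $\Theta(p+rx_0,sr)\to4\pi^2$ for every $s>0$, and \eqref{rho} implies $\varrho=o(r)$. By \eqref{rho} again, $\Theta_{n_\infty}(0,s)\geq3\pi^2$ for every $s>0$, so $x_0=0$. Since $r>\varrho$, the definition of $r$ yields in the limit a point $x$ with $|x|=1$ and $\Theta_{n_\infty}(x,\theta)\geq\eta_0$. This contradicts \eqref{theta}.

Hence $c\neq0$, and $\{U=0\}$ is a round circle with centre $x_0$ and radius $|c|^{1/2}$. Outside any neighbourhood of this circle, the rescaled maps eventually have no zeros. On the boundary of each small disc normal to the circle, $n_\infty$ has degree $\pm1$, so these discs eventually contain zeros. This proves the Hausdorff convergence of the rescaled zero sets, and shows that
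\begin{equation}\label{radius}
\rho_\ve=(|c|^{1/2}+o(1))\,\ve r .
\end{equation}
Statement (iii) follows with $x_\ve:=\ve(p+rx_0)$ and with $c/|c|$ in place of $c$.
\end{proof}

\begin{proof}[Proof of (i) and (ii)]
We keep the notation of the previous proof. On the singular circle, $dU$ is a nonzero multiple of a Riemannian submersion. So $\Theta_{n_\infty}(x,0^+)$ equals $2\pi^2$ on the circle and $0$ elsewhere. Let $\delta$ be as in Lemma \ref{linear}. By Dini's theorem, applied to $\max(\Theta_{n_\infty}(\cdot,s),2\pi^2)$, there is $s\in(0,1)$ such that $\Theta_{n_\infty}(x,s)\leq2\pi^2+\delta/2$ for all $|x|\leq2$. Consequently $\Theta(x,sr)\leq2\pi^2+\delta$ for all $x\in B_{2r}(p)$ when $\ve$ is small.

Cover $B_r(p)$ by a bounded number of balls of radius $sr/8$, and apply Lemma \ref{linear} in each. By \eqref{I}, and since $\log R=o(r)$, we get $I\leq Cr$. Then \eqref{DI} gives
\begin{equation}\label{half}
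r\geq C^{-1}R^{2/3},\qquad D\leq Cr .
\end{equation}

It remains to bound $r$ from above. For $y\in\im\HH$ consider the $1$-form $\alpha_y:=\frac12\langle yx,dx\rangle$. Its differential is the constant form $\omega_y(v,v')=\langle yv,v'\rangle$. Let $\vol$ be the area form of $\SF^2$, and set $\tau(y):=c-(c\cdot y)y$. For a smooth map $n$ into $\SF^2$ define
\[
\Xi(n):=\sum_{l=1}^3\tau_l(n)\,\alpha_{e_l}\wedge n^*\vol .
\]
The forms $\tau_l(n)\,n^*\vol$ are closed, being pulled back from a surface. Hence $d\Xi(n)=\omega_{\tau(n)}\wedge n^*\vol$.

Since $\tau(n)\perp n$, these two quaternions anticommute. So $\omega_{\tau(n)}$ has type $(2,0)+(0,2)$ for the complex structure $n$. The pull-back of $\vol$ by the complex linear part of $dn$ has type $(1,1)$, and its wedge product with $\omega_{\tau(n)}$ vanishes. Every remaining term contains the antilinear part of $dn$, so
\begin{equation}\label{dXi}
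|d\Xi(n)|\leq C|\nabla n|\,q(n)^{1/2}.
\end{equation}

Fix $L>1+|x_0|+|c|^{1/2}$ and let $B:=B_{Lr}(p+rx_0)$. The map $n=u/|u|$ is smooth on $\overline{B_R}\setminus B$, where $|u|\geq\frac12$. We compute the flux of $\Xi(n)$ through the two boundary spheres.

On $\partial B_R$ we have $n=h$. The tangent vector $hx=xi$ lies in the kernel of $dh$, and $\alpha_{\tau(h)}(hx)=\frac12|x|^2\,\tau(h)\cdot h=0$. Thus the restriction of $\Xi(n)$ to $\partial B_R$ vanishes.

On $\partial B$ we may move the origin to the centre of $B$, since this changes each $\alpha_{e_l}$ by an exact form. By $C^1$ convergence, the flux divided by $r^2$ tends to the flux of $\Xi(n_\infty)$ through $\partial B_L$, computed with $x_0=0$. On this sphere, $n_\infty$ is a Hopf fibration followed by a diffeomorphism. Its fibre over $y$ is a circle $t\mapsto xe^{at}$ on which $xa\bar x=c+\lambda y$, for some $\lambda>0$. The integral of $\alpha_{\tau(y)}$ over this fibre is
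\[
\pi\,\tau(y)\cdot(c+\lambda y)=\pi\big(|c|^2-(c\cdot y)^2\big).
\]
Integrating over $y\in\SF^2$, we obtain
\[
\Big|\int_{\partial B}\Xi(n)\Big|=\Big(\frac{8\pi^2}3|c|^2+o(1)\Big)r^2 .
\]

Stokes' theorem, \eqref{dXi} and \eqref{half} now give
\[
r^2\leq C\Big(\int_{B_R\setminus B}|\nabla n|^2\Big)^{1/2}D^{1/2}\leq CR\,r^{1/2},
\]
that is, $r\leq CR^{2/3}$. Together with \eqref{half} and \eqref{radius}, this proves (ii). Finally $I\leq Cr\leq CR^{2/3}$, and dividing \eqref{both} by $R^2$ proves (i).
\end{proof}

\end{document}
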